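\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Complex manifolds with boundary that embed in no compact complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The compact embedding problem asks whether every relatively compact domain of a complex manifold is a submanifold of a compact complex manifold, of any dimension and not necessarily K\"ahler. We show that the answer is no. Given a compact curve with ample normal bundle, an arbitrarily small change of the complex structure near the curve, trivial to any prescribed finite order, leaves no nonconstant holomorphic map from a neighbourhood of the curve to any compact complex manifold. We deduce that the complement of a ball in $\PP^2$ has complex structures with no nonconstant meromorphic map to any compact complex space. We also obtain compact real analytic Levi nondegenerate CR manifolds whose CR maps to compact complex manifolds are all constant.

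\medskip\noindent
{\sc R\'esum\'e.} Nous montrons qu'un domaine relativement compact d'une vari\'et\'e complexe peut ne se plonger dans aucune vari\'et\'e complexe compacte, k\"ahl\'erienne ou non. Les exemples sont des voisinages de courbes \`a fibr\'e normal ample. Nous en d\'eduisons un \'enonc\'e analogue pour des vari\'et\'es CR compactes analytiques r\'eelles, de forme de Levi non d\'eg\'en\'er\'ee.
\end{abstract}

\maketitle

\section{Introduction.}

The \emph{compact embedding problem} asks whether every relatively compact domain of a complex manifold is biholomorphic to a locally closed submanifold of some compact complex manifold $X$. The dimension of $X$ is free, and $X$ need not be K\"ahler. The problem has a CR version. A real analytic CR manifold always embeds in a complex manifold \cite{AF}, and one asks whether a compact one always embeds in a compact complex manifold.

For domains in Stein manifolds one can take $X=\PP^N$. The same is true for compact strictly pseudoconvex CR manifolds of dimension at least five \cite{BdM}. Obstructions appear in the pseudoconcave case, and those known to us all restrict $X$.

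When $X$ has the dimension of the domain, the constructions of Rossi \cite{Ro} and Andreotti--Siu \cite{AS} give pseudoconcave surfaces that are open subsets of no compact surface. When $X$ is projective, the strongest results are recent. Falla Luza and Loray \cite{FL} constructed neighbourhoods of rational curves of positive self-intersection without nonconstant meromorphic functions; see \cite{Lv} for other non-algebraic neighbourhoods and \cite{FLP} for higher dimensions. When the curve moves in a connecting family, Campana's algebraicity criterion \cite{Ca} carries such results over to compact K\"ahler targets.

These arguments turn an embedding into meromorphic functions, and they say nothing about a general compact $X$. Curves with ample normal bundle do occur in non-K\"ahler manifolds. Compact twistor spaces contain them, exist in abundance \cite{Ta}, and are K\"ahler in only two cases \cite{Hi}. We have not found the problem stated in print without a restriction on $X$, and we know of no earlier counterexample to it.

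We answer it here in the negative. Our main result, Theorem \ref{main}, concerns a curve $C$ with ample normal bundle and a fixed target manifold $Z$, which may be noncompact and may have countably many components. It says that a small change of the complex structure near $C$ destroys all nonconstant holomorphic maps from neighbourhoods of $C$ to $Z$. A single such $Z$ contains every compact complex manifold, and we obtain the following consequences.
\begin{enumerate}
\item Let $C$ be a smooth compact curve, of any genus, with ample normal bundle in a complex manifold of any dimension. After an arbitrarily small deformation, trivial to any given order along $C$, no neighbourhood of $C$ has a nonconstant holomorphic map to a compact complex manifold (Corollary \ref{compact}).
\item The complement of an open ball in $\PP^2$ has complex structures, arbitrarily close to the standard one and with strictly pseudoconcave boundary, for which every meromorphic map to a compact complex space is constant (Corollary \ref{ball}). With the target $\PP^1$, this recovers the existence of neighbourhoods without meromorphic functions proved in \cite{FL}.
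\item For every $q\geq1$ there is a compact real analytic CR manifold of hypersurface type, with nondegenerate Levi form of signature $(1,q)$, whose CR maps to compact complex manifolds are all constant (Corollary \ref{CR}).
\end{enumerate}
The last statement is global in nature, since these CR manifolds are hypersurfaces in complex manifolds. It thus differs from the failure of local embeddability for smooth structures found in \cite{Ni,LeB}. One case of the CR problem is not settled here: that of real analytic strictly pseudoconvex manifolds of dimension three (see Remark \ref{open}).

The proof plays two known facts against each other. A map defined near a submanifold with positive normal bundle is determined by a finite jet, while neighbourhoods of a positive curve depend on infinitely many parameters; see Griffiths \cite{Gr} and Mishustin \cite{Mi}. We sort the jets of maps into countably many types, each depending on boundedly many parameters. A variation of the complex structure of high enough order then imposes more conditions than a given type can meet. The variation is a version with parameters of Schiffer's interior variation of a Riemann surface.

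\section{Notation and preliminary results.}

Complex manifolds and complex spaces are Hausdorff and have countable topology. A target manifold $Z$ may have components of different dimensions. A \emph{curve} is a compact connected complex submanifold of dimension one. A smooth function or tensor \emph{vanishes to order $m$} along a submanifold if its derivatives of order less than $m$ are zero there.

\subsection{Infinitesimal neighbourhoods.}

If $Y$ is a closed complex submanifold with ideal sheaf $\cI$, we write $Y_k=(Y,\cO/\cI^{k+1})$.

\begin{lemm}\label{jets}
Let $J$ and $J'$ be complex structures on a manifold $U$, and let $Y$ be a closed $J$-complex submanifold. Suppose that $J'-J$ vanishes to order $m\geq1$ along $Y$. Then $Y$ is $J'$-complex, and the spaces $Y_{m-1}$ defined by $J$ and by $J'$ are canonically isomorphic. If $m\geq2$, the two holomorphic normal bundles are the same.
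\end{lemm}

\begin{proof}
The first assertion holds because $J'=J$ at the points of $Y$. Take $J$-holomorphic coordinates $(z,w)$ with $Y=\{w=0\}$, and let $F$ be $J'$-holomorphic. Since $dF\circ J-i\,dF=dF\circ(J-J')$, the form $\bar\partial_JF$ vanishes to order $m$ along $Y$. So the Taylor polynomial of $F$ of degree $m-1$ in $(w,\bar w)$ does not involve $\bar w$, and its coefficients are holomorphic in $z$. Thus $F$ agrees to order $m$ with a $J$-holomorphic function.

By symmetry, the two sheaves of holomorphic functions have the same image in the sheaf of smooth functions modulo those vanishing to order $m$ along $Y$. For each structure this image is $\cO/\cI^m$. The last assertion follows by considering $\cI/\cI^2$.
\end{proof}

\subsection{Curves with ample normal bundle.}

Let $C$ be a curve of genus $g$ in a complex manifold of dimension $n\geq2$, with ample normal bundle $N$. Put
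$$S^k=\operatorname{Sym}^kN^*=\cI^k/\cI^{k+1},\qquad s_k=\operatorname{rank}S^k .$$
By \cite{Ha}, $N$ has positive degree, the bundles $\operatorname{Sym}^kN$ are ample for $k\geq1$, and $H^1(C,F\otimes\operatorname{Sym}^kN)=0$ for every vector bundle $F$ and all large $k$. Ample bundles have no nonzero map to $\cO_C$. With Serre duality this gives
\begin{equation}\label{vanish}
H^0(C,S^k)=0\quad(k\geq1),\qquad H^0(C,F\otimes S^k)=0\quad(k\geq k(F)).
\end{equation}
Since $\deg S^k=-s_k\,k\deg N/(n-1)$, the Riemann--Roch theorem gives
\begin{equation}\label{RR}
h^1(C,T_C\otimes S^k)\geq s_k\Big(\frac{k\deg N}{n-1}+3g-3\Big).
\end{equation}

\begin{lemm}\label{unique}
Let $Z$ be a complex manifold and $k\geq1$. Let $f,f':C_k\to Z$ be morphisms that agree on $C_{k-1}$, and let $u$ be their restriction to $C$. If $H^0(C,u^*T_Z\otimes S^k)=0$, then $f=f'$.

In particular, a holomorphic map from a connected neighbourhood of $C$ to $Z$ that is constant on $C$ is constant.
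\end{lemm}

\begin{proof}
Near a point of $C$, represent $f$ and $f'$ by holomorphic maps $F$ and $F'$ written in a chart of $Z$. The components of $F-F'$ lie in $\cI^k$. By the chain rule, their classes modulo $\cI^{k+1}$ define a global holomorphic section of $u^*T_Z\otimes S^k$. This section is zero, so $f=f'$.

If $u$ is constant, $u^*T_Z$ is trivial. By \eqref{vanish} and induction on $k$, the map agrees with a constant on every $C_k$, so it is constant.
\end{proof}

For a nonconstant holomorphic map $u:C\to Z$, the sheaf morphism $du:T_C\to u^*T_Z$ is injective. Let $Q_u$ be its cokernel.

\begin{defi}
Let $\nu\geq1$. A nonconstant holomorphic map $u:C\to Z$ has \emph{height at most $\nu$} if, for all $j\geq\nu$,
$$H^0(C,u^*T_Z\otimes S^j)=0\qquad\text{and}\qquad h^0(C,Q_u\otimes S^j)\leq\nu s_j .$$
\end{defi}

\begin{lemm}\label{height}
Every nonconstant $u$ has height at most $\nu$ for some $\nu$. For such a $\nu$ and every $k\geq\nu$, the kernel $K_{u,k}$ of
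$$du:H^1(C,T_C\otimes S^k)\longrightarrow H^1(C,u^*T_Z\otimes S^k)$$
has dimension at most $\nu s_k$.
\end{lemm}

\begin{proof}
The torsion subsheaf of $Q_u$ has a finite length $\lambda$, and the quotient by it is locally free. By \eqref{vanish}, for large $j$ we have $H^0(C,u^*T_Z\otimes S^j)=0$ and $h^0(C,Q_u\otimes S^j)=\lambda s_j$. This proves the first assertion. By the long exact sequence, $K_{u,k}$ is a quotient of $H^0(C,Q_u\otimes S^k)$, which proves the second.
\end{proof}

\subsection{Spaces of maps.}

\begin{theo}[Douady \cite{Do}, Pourcin \cite{Po}, Fujiki \cite{Fu}]\label{douady}
Let $\cC\to V$ be a proper flat morphism of complex spaces and let $Z$ be a complex manifold. The functor that assigns to a complex space $T$ over $V$ the set of morphisms $\cC\times_VT\to Z$ is represented by a complex space $\Hom_V(\cC,Z)$ over $V$. This space has countable topology.
\end{theo}

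The points of $\Hom_V(\cC,Z)$ are the pairs $(t,f)$ with $t\in V$ and $f:\cC_t\to Z$. Through graphs, it is a subspace of the product of $V$ with the Douady space of $\cC\times Z$, and the countability proved in \cite{Fu} is that of the Douady space. When $V$ is a point we write $\Hom(\cC,Z)$.

\begin{defi}
Let $C$ be a curve with ample normal bundle and let $\nu,d\geq1$. A morphism $f:C_\nu\to Z$ is \emph{of type $(\nu,d)$} if its restriction to $C$ is nonconstant of height at most $\nu$, and $\Hom(C_\nu,Z)$ has dimension at most $d$ at the point $f$.
\end{defi}

By Lemmas \ref{unique} and \ref{height}, every nonconstant holomorphic map from a connected neighbourhood of $C$ to $Z$ restricts, for some pair $(\nu,d)$, to a morphism of type $(\nu,d)$ on $C_\nu$.

The next statement lets us treat all compact targets at once.

\begin{prop}\label{universal}
There is a complex manifold $Z_0$, with countable topology, such that every compact connected complex manifold is biholomorphic to a submanifold of $Z_0$.
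\end{prop}

\begin{proof}
There are countably many closed smooth manifolds up to diffeomorphism, for instance by Cheeger's finiteness theorem \cite{Ch}. Fix one of them, $M$.

Kuranishi's theorem \cite{Ku} attaches to each complex structure $J$ on $M$ a holomorphic family $\mathcal X\to T$ of compact complex manifolds, over an analytic subset $T$ of a ball, with the following property: every complex structure on $M$ that is close enough to $J$ in the $C^\infty$ topology is isomorphic to a fibre. The space of complex structures on $M$ has a countable base. So countably many of these families contain all complex structures on $M$, up to isomorphism.

Partition each base $T$ into countably many locally closed complex submanifolds, by taking successive singular loci. The part of $\mathcal X$ over each piece is a complex manifold. Let $Z_0$ be the disjoint union of all these manifolds, for all $M$.
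\end{proof}

\subsection{Variation of the complex structure in a slab.}

\begin{defi}
A \emph{slab} in a complex manifold $U$ of dimension $n$ is an open set $S$ with a holomorphic chart $(z,w):S\to\Delta\times\CC^{n-1}$, where $\Delta\subset\CC$ is a disc, such that:
\begin{enumerate}
\item the image of the chart contains $\Delta\times\{0\}$, and $w$ is bounded;
\item $z^{-1}(K)$ is closed in $U$ for every compact set $K\subset\Delta$.
\end{enumerate}
A curve $C$ \emph{crosses} the slab if $C\cap S=\{w=0\}$.
\end{defi}

Every curve $C$ in a complex manifold $W$ crosses a slab in some neighbourhood $U$ of $C$. Indeed, take a chart onto a neighbourhood of $\overline\Delta\times\overline B$, where $B$ is a ball centred at $0$, in which $C=\{w=0\}$. Then put $U=W\setminus(\overline\Delta\times\partial B)$ and $S=\Delta\times B$.

Let $J$ be the complex structure of $U$. Let $\mu$ be a smooth function on $S$ that is holomorphic in $w$, satisfies $|\mu|<1$, and is supported in $z^{-1}(K)$ for a compact set $K\subset\Delta$. Define an almost complex structure $J_\mu$ on $S$ by declaring that the vector fields
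\begin{equation}\label{fields}
\frac{\partial}{\partial\bar z}-\mu\frac{\partial}{\partial z},\qquad
\frac{\partial}{\partial\bar w_1},\ \dots,\ \frac{\partial}{\partial\bar w_{n-1}}
\end{equation}
span its $(0,1)$-vectors. Since $z^{-1}(K)$ is closed in $U$, we can extend $J_\mu$ by $J$ to all of $U$. The fields \eqref{fields} commute, so $J_\mu$ is a complex structure by the Newlander--Nirenberg theorem.

A function $F$ on an open subset of $S$ is $J_\mu$-holomorphic if and only if it is holomorphic in $w$ and
\begin{equation}\label{beltrami}
\partial_{\bar z}F=\mu\,\partial_zF .
\end{equation}
In particular the functions $w_a$ are $J_\mu$-holomorphic. If $\mu$ vanishes to order $m$ along a curve, then so does $J_\mu-J$.

\section{Neighbourhoods of curves without holomorphic maps.}

\subsection{Main theorem.}

Complex structures on $U$ are given the topology of uniform convergence of all derivatives on compact sets.

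\begin{theo}\label{main}
Let $(U,J)$ be a complex manifold of dimension $n\geq2$. Let $C\subset U$ be a curve with ample normal bundle $N$ that crosses a slab $S$. Let $Z$ be a complex manifold and let $\ell\geq2$. Then every neighbourhood of $J$ contains a complex structure $J'$ with the following properties.
\begin{enumerate}
\item[(a)] $J'=J$ outside $S$, and $J'-J$ vanishes to order $\ell$ along $C$.
\item[(b)] Every holomorphic map from a connected neighbourhood of $C$ in $(U,J')$ to $Z$ is constant.
\end{enumerate}
Suppose moreover that $n=2$, that $N$ is generated by its sections, and that $H^1(C,N)=0$. Then we can also require:
\begin{enumerate}
\item[(c)] There are distinct curves $C^1,C^2,\dots$ in $(U,J')$ such that {\rm(b)} holds with $C$ replaced by any $C^i$. No three of them have a common point, and every neighbourhood of $C$ contains all but finitely many of them.
\end{enumerate}
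\end{theo}

\noindent\emph{First step: removing the maps of one type.}

The factor $P$ in the next statement will serve to leave other curves undisturbed.

\begin{prop}\label{step}
Let $U$, $J$, $C$, $S$ and $Z$ be as in Theorem \ref{main}. Let $P$ be a bounded holomorphic function on $S$ with $P(z,0)\not\equiv0$, and let $\nu,d\geq1$. For every large $k>\nu$ there are functions
$$\mu=P(z,w)\sum_{|\alpha|=k}\chi_\alpha(z)\,w^\alpha,\qquad\chi_\alpha\in C_c^\infty(\Delta),$$
with $J_\mu$ arbitrarily close to $J$, that have the following property. If $C_k$ is formed with respect to $J_\mu$, then no morphism $C_k\to Z$ restricts to a morphism of type $(\nu,d)$ on $C_\nu$.
\end{prop}

Here $C_\nu$ is the same for $J$ and $J_\mu$, by Lemma \ref{jets}.

\begin{proof}
Take any $k>\nu$ with $k\deg N/(n-1)+3g-3>\nu+d$, and put $V=H^1(C,T_C\otimes S^k)$. By \eqref{RR},
\begin{equation}\label{count}
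\dim V>\nu s_k+d .
\end{equation}

Choose a disc $D\Subset\Delta$ on which $P(z,0)$ has no zero, and view it as a subset of $C$. Every class in $V$ has a Dolbeault representative with compact support in $D$. Indeed, let $D'\Subset D$ be a smaller disc. Any representative equals $\bar\partial\beta$ on the open Riemann surface $C\setminus\overline{D'}$. Subtract $\bar\partial(\rho\beta)$, where $\rho$ vanishes near $\overline{D'}$ and equals $1$ outside a compact subset of $D$.

Applying this to a basis of $V$, we find functions $\chi_{t,\alpha}\in C_c^\infty(D)$, linear in $t\in V$, such that the form
$$\theta_t=P(z,0)\sum_{|\alpha|=k}\chi_{t,\alpha}(z)\,w^\alpha\,d\bar z\otimes\frac{\partial}{\partial z}$$
represents the class $t$. Put
$$\mu_t=P(z,w)\sum_{|\alpha|=k}\chi_{t,\alpha}(z)\,w^\alpha .$$
Let $V_0\subset V$ be a ball centred at $0$ on which $|\mu_t|<1$. For $t\in V_0$, write $J_t=J_{\mu_t}$, and let $C_k(t)$ be the $k$-th infinitesimal neighbourhood of $C$ for $J_t$. By Lemma \ref{jets}, the neighbourhoods of order less than $k$ do not depend on $t$.

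\begin{lemm}\label{compare}
Let $f:C_k(t)\to Z$ and $f':C_k(t')\to Z$ be morphisms that agree on $C_\nu$. Suppose that their restriction $u$ to $C$ is nonconstant of height at most $\nu$. Then $t-t'\in K_{u,k}$. If $t=t'$, then $f=f'$.
\end{lemm}

\begin{proof}
We have $H^0(C,u^*T_Z\otimes S^j)=0$ for $j\geq\nu$. So Lemma \ref{unique} shows, by induction, that $f$ and $f'$ agree on $C_{k-1}$, and that $f=f'$ if $t=t'$.

Near a point of $C$, represent $f$ by a $J_t$-holomorphic map $F$ and $f'$ by a $J_{t'}$-holomorphic map $F'$, written in the same chart of $Z$. Then $F-F'$ vanishes to order $k$ along $C$. In the slab both maps are holomorphic in $w$, so
$$F-F'=\sum_{|\alpha|=k}\delta_\alpha(z)\,w^\alpha+O(|w|^{k+1})$$
with smooth coefficients $\delta_\alpha$. Away from the supports of $\mu_t$ and $\mu_{t'}$, both maps are $J$-holomorphic, and the leading term of $F-F'$ is a holomorphic section of $u^*T_Z\otimes S^k$. These leading terms do not depend on the representatives $F$ and $F'$. They change by the Jacobian matrix when the chart of $Z$ changes. Hence they define a global smooth section $\delta$ of $u^*T_Z\otimes S^k$.

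In the slab, \eqref{beltrami} gives
\begin{align*}
\partial_{\bar z}(F-F')&=\mu_t\,\partial_zF-\mu_{t'}\,\partial_zF'\\
&=P(z,0)\sum_{|\alpha|=k}\chi_{t-t',\alpha}(z)\,w^\alpha\,\partial_zu+O(|w|^{k+1}).
\end{align*}
Therefore $\bar\partial\delta=du(\theta_{t-t'})$ on all of $C$. This says that $t-t'\in K_{u,k}$.
\end{proof}

We now let $t$ vary. Add the fields $\partial/\partial\bar t_i$ to \eqref{fields}, with $\mu=\mu_t$. Since $\mu_t$ is holomorphic in $t$, all these fields commute. We obtain a complex structure on $V_0\times U$ for which the projection to $V_0$ is a holomorphic submersion with fibres $(U,J_t)$. It differs from the product structure by a tensor that vanishes to order $k$ along $V_0\times C$.

Let $\cC$ be the $k$-th infinitesimal neighbourhood of $V_0\times C$. It is proper and flat over $V_0$, with fibres $C_k(t)$. By Lemma \ref{jets}, it contains $V_0\times C_\nu$ as a subspace over $V_0$. Theorem \ref{douady} thus provides a complex space $H=\Hom_{V_0}(\cC,Z)$ and two holomorphic maps
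$$\pi:H\to V_0,\quad(t,f)\mapsto t,\qquad\qquad p:H\to\Hom(C_\nu,Z),\quad(t,f)\mapsto f|_{C_\nu}.$$

Let $h=(t,f)$ be a point of $H$ such that $p(h)$ is of type $(\nu,d)$, and let $u=f|_C$. By Lemma \ref{compare}, $\pi$ maps the fibre $p^{-1}(p(h))$ injectively into the affine subspace $t+K_{u,k}$. By Lemma \ref{height}, this fibre has dimension at most $\nu s_k$. The target of $p$ has dimension at most $d$ at $p(h)$. With \eqref{count} we get
$$\dim_hH\leq d+\nu s_k<\dim V .$$
So all such points $h$ lie in the open subset of $H$ where the local dimension is less than $\dim V$. This subset has countable topology, and so its image under $\pi$ has Lebesgue measure zero in $V_0$. For every $t$ outside that image, $\mu=\mu_t$ has the required property. Such $t$ can be taken arbitrarily close to $0$.
\end{proof}

\noindent\emph{Second step: removing all types.}

\begin{proof}[Proof of Theorem \ref{main}]
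We give the construction in the case where (c) is required. To obtain only (a) and (b), in any dimension, choose no new curves below, keep only the triples with $i=0$, and take $P=1$.

Put $C^0=C$, $J_0=J$ and $k_0=\ell$. List all triples of integers $(i,\nu,d)$ with $i\geq0$ and $\nu,d\geq1$ in a sequence $(i_j,\nu_j,d_j)_{j\geq1}$ such that $i_j\leq j$. Fix a disc $\Delta'\Subset\Delta$, and discs $\Delta_j\Subset\Delta'$ with pairwise disjoint closures. Fix also $\varepsilon>0$ and a complete translation invariant distance on the Fr\'echet space of smooth endomorphisms of $TU$.

We construct, for $j\geq1$, a complex structure $J_j$, a curve $C^j$ and an integer $k_j$. With
$$m_j=1+\max(k_{j-1},\nu_j),$$
they will satisfy the following conditions.
\begin{enumerate}
\item[(i)] $C^j$ is a curve for $J_{j-1}$, with ample normal bundle, contained in the $1/j$-neighbourhood of $C$ for a fixed Riemannian metric. It meets $z^{-1}(\Delta')$ in the graph $w=\sigma_j(z)$ of a smooth function on $\Delta'$. It differs from $C^0,\dots,C^{j-1}$, and contains no point common to two of them.
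\item[(ii)] $J_j-J_{j-1}$ is supported in $z^{-1}(\Delta_j)$, lies at distance less than $2^{-j}\varepsilon$ from $0$, and vanishes to order $m_j$ along $C^0,\dots,C^j$.
\item[(iii)] $k_j\geq m_j$. For the structure $J_j$, no morphism from the $k_j$-th infinitesimal neighbourhood of $C^{i_j}$ to $Z$ restricts to a morphism of type $(\nu_j,d_j)$.
\end{enumerate}
Suppose that this has been done up to $j-1$, and put $\sigma_0=0$.

\smallskip
\emph{Choice of the curve.} By (ii) and Lemma \ref{jets}, $C^0,\dots,C^{j-1}$ are curves for $J_{j-1}$ with unchanged normal bundles. Since $H^1(C,N)=0$, Kodaira's theorem \cite{Ko} applies to $C$ in $(U,J_{j-1})$. It says that $C$ belongs to a holomorphic family of curves parametrized by a neighbourhood of $0$ in $H^0(C,N)$, whose infinitesimal displacement map is the identity.

Let $A$ be the finite set of points common to two of the curves $C^0,\dots,C^{j-1}$. Since $N$ is generated by its sections, it has a nonzero section $s$ with no zero on $A\cap C$. For small $\tau\neq0$, the member of the family with parameter $\tau s$ avoids $A$ and differs from the earlier curves. Its normal bundle has the same degree as $N$, so it is ample. It is $C^1$-close to $C$. Since $z^{-1}(\overline{\Delta'})$ is closed in $U$, it therefore meets $z^{-1}(\Delta')$ in a graph. We take this curve as $C^j$, and (i) holds.

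\smallskip
\emph{Choice of the structure.} On $S_j=z^{-1}(\Delta_j)$ we still have $J_{j-1}=J$. So $\sigma_0,\dots,\sigma_j$ are holomorphic on $\Delta_j$. Put $i=i_j$. With the chart $(z,w-\sigma_i(z))$, the set $S_j$ is a slab in $(U,J_{j-1})$ crossed by $C^i$. The function
$$P=\prod_{0\leq a\leq j,\ a\neq i}\big(w-\sigma_a(z)\big)^{m_j}$$
is bounded and holomorphic on $S_j$. It does not vanish identically on $C^i\cap S_j$, because the curves are distinct.

Apply Proposition \ref{step} to this slab, with $(\nu,d)=(\nu_j,d_j)$ and with some $k=k_j\geq m_j$. Let $J_j$ be the resulting structure, taken close enough to $J_{j-1}$. The function $\mu$ vanishes to order $k_j$ along $C^i$. Because of the factor $P$, it vanishes to order $m_j$ along the other curves. So (ii) and (iii) hold.

\smallskip
\emph{Passage to the limit.} By (ii), $J_j$ converges to a smooth almost complex structure $J'$ at distance less than $\varepsilon$ from $J$. Its Nijenhuis tensor is the limit of those of the $J_j$, so $J'$ is a complex structure. We have $m_{j+1}>k_j\geq m_j$. Hence, along $C^0,\dots,C^j$,
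\begin{itemize}
\item $J'-J_{j-1}$ vanishes to order $m_j\geq\nu_j+1$;
\item $J'-J_j$ vanishes to order $k_j+1$.
\end{itemize}
This gives (a). It also shows that all the $C^i$ are curves for $J'$, with unchanged normal bundles.

Let $f$ be a nonconstant holomorphic map to $Z$ from a connected neighbourhood of some $C^i$, $i\geq0$, in $(U,J')$. It restricts to a morphism of some type $(\nu,d)$. Take $j$ with $(i_j,\nu_j,d_j)=(i,\nu,d)$. By Lemma \ref{jets}, the infinitesimal neighbourhoods of $C^i$ of order at most $k_j$ are the same for $J'$ and $J_j$. The restriction of $f$ to the one of order $k_j$ then contradicts (iii). This proves (b) for every $C^i$. The remaining assertions of (c) follow from (i).
\end{proof}

\begin{rema}
The proof uses only the restrictions of $f$ to the infinitesimal neighbourhoods. So (b) also holds for morphisms from the formal neighbourhood of $C$ to $Z$.
\end{rema}

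\subsection{Maps to compact manifolds.}

\begin{coro}\label{compact}
Let $C$ be a curve with ample normal bundle in a complex manifold $(W,J)$ of dimension at least two, and let $\ell\geq2$. There is a neighbourhood $U$ of $C$ on which $J$ is a limit of complex structures $J'$ with the following properties:
\begin{enumerate}
\item $J'-J$ vanishes to order $\ell$ along $C$;
\item every holomorphic map from a connected neighbourhood of $C$ in $(U,J')$ to a compact complex manifold is constant.
\end{enumerate}
In particular, no neighbourhood of $C$ in $(U,J')$, however small, embeds in a compact complex manifold.
\end{coro}

\begin{proof}
Choose $U$ so that $C$ crosses a slab in $U$. Apply Theorem \ref{main} with the manifold $Z_0$ of Proposition \ref{universal} as target.
\end{proof}

\subsection{Meromorphic maps on surfaces.}

Meromorphic maps are understood in the sense of Remmert, and complex spaces are reduced in this subsection.

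\begin{coro}\label{mero}
Suppose in Theorem \ref{main} that $n=2$, that $N$ is generated by its sections, and that $H^1(C,N)=0$. Take $Z=Z_0$, and let $J'$ satisfy {\rm(c)}. Then every meromorphic map from a connected neighbourhood of $C$ in $(U,J')$ to a compact complex space is constant.
\end{coro}

\begin{proof}
Let $f$ be such a map, defined on $U'$, with values in $X$. Let $Y$ be the smallest closed analytic subset of $X$ that contains the image of $f$. It is irreducible because $U'$ is connected. Let $\widetilde Y\to Y$ be a resolution of singularities \cite{BM}. The image of $f$ lies in no proper analytic subset of $Y$. So $f$ lifts to a meromorphic map $\tilde f$ from $U'$ to the compact manifold $\widetilde Y$.

The indeterminacy set of $\tilde f$ is discrete, so it has finitely many points in a compact neighbourhood of $C$. Each of these points lies on at most two of the curves $C^i$. Hence, for large $i$, the curve $C^i$ lies in $U'$ and $\tilde f$ is holomorphic near it. By (c), $\tilde f$ is constant near $C^i$. It is then constant on $U'$.
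\end{proof}

\begin{coro}\label{ball}
Let $\Omega=\{|x_2|^2<|x_0|^2+|x_1|^2\}\subset\PP^2$ be the complement of a closed ball. On a fixed neighbourhood of $\overline\Omega$ there are complex structures, arbitrarily close to the standard one, for which $\partial\Omega$ is strictly pseudoconcave and every meromorphic map from $\Omega$ to a compact complex space is constant.
\end{coro}

\begin{proof}
Let $U=\{|x_2|^2<2(|x_0|^2+|x_1|^2)\}$ and $C=\{x_2=0\}$. Put $z=x_1/x_0$ and $w=x_2/x_0$. The function $z$ is a holomorphic map from $U$ to $\PP^1$, so $S=\{|z|<1\}$ is a slab in $U$. It is crossed by $C$, whose normal bundle is $\cO(1)$. Apply Corollary \ref{mero}. Strict pseudoconcavity of $\partial\Omega$ is preserved when the complex structure changes little in the $C^1$ sense.
\end{proof}

\begin{rema}
For rational curves in surfaces this gives a complete answer. Let $e$ be the self-intersection. If $e\leq0$, every germ of surface along the curve is isomorphic to the germ of the total space of $\cO(e)$ along its zero section \cite{Gr2,Sa}. It therefore embeds in a Hirzebruch surface. If $e\geq1$, Corollary \ref{mero} applies. So all germs of self-intersection $e$ embed in compact complex manifolds if and only if $e\leq0$.
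\end{rema}

\subsection{Embedding of CR structures.}

\begin{coro}\label{CR}
For every $q\geq1$ there is a compact connected real analytic hypersurface $M$ in a complex manifold of dimension $q+2$ such that:
\begin{enumerate}
\item the Levi form of $M$ is nondegenerate of signature $(1,q)$;
\item every CR map of class $C^1$ from $M$ to a compact complex manifold is constant.
\end{enumerate}
\end{coro}

\begin{proof}
Put $n=q+2$. On $\PP^n\setminus\{x_0=x_1=0\}$ consider the function
$$\rho=\frac{|x_2|^2+\dots+|x_n|^2}{|x_0|^2+|x_1|^2}-1,$$
and let $U=\{\rho<1\}$. The hyperquadric $Q=\{\rho=0\}$ is compact and connected, and its Levi form has signature $(1,q)$. It contains the line
$$C=\{x_2=x_0,\ x_3=x_1,\ x_a=0\text{ for }a\geq4\},$$
whose normal bundle $\cO(1)^{\oplus(n-1)}$ is ample. The functions
$$z=\frac{x_1}{x_0},\qquad w=\Big(\frac{x_2}{x_0}-1,\ \frac{x_3}{x_0}-z,\ \frac{x_4}{x_0},\ \dots,\ \frac{x_n}{x_0}\Big)$$
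make $\{|z|<1\}$ a slab in $U$ crossed by $C$. Apply Theorem \ref{main} with $Z=Z_0$. Take $J'$ so close to $J$ that the Levi form of $Q$ in $(U,J')$ still has signature $(1,q)$.

We next replace $Q$ by a hypersurface that is real analytic for $J'$ and still contains $C$. Let $U_1=\{|\rho|<1/2\}$. By Grauert's embedding theorem \cite{Gr1} and Cartan's Theorem A \cite{Car}, there are finitely many real analytic functions $g_1,\dots,g_r$ on $(U,J')$ that generate the ideal of the real analytic submanifold $C$ at each point of the compact set $\overline{U_1}$. Since $\rho$ vanishes on $C$, a partition of unity gives smooth functions $a_1,\dots,a_r$ on $U$ with $\rho=\sum a_jg_j$ near $\overline{U_1}$.

Approximate each $a_j$, in the $C^2$ sense on $\overline{U_1}$, by a real analytic function $a_j'$. Put
$$M=\Big\{x\in U_1:\ \sum a_j'(x)g_j(x)=0\Big\}.$$
If the approximation is close enough, $M$ is a compact real analytic hypersurface diffeomorphic to $Q$, with Levi form of signature $(1,q)$. It contains $C$.

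Let $f:M\to X$ be a CR map of class $C^1$ to a compact complex manifold. The Levi form of $M$ has eigenvalues of both signs. By Lewy's extension theorem \cite{Bo}, applied in charts of $X$, the map $f$ extends holomorphically to a full neighbourhood of each point of $M$. The germs of these extensions are unique, because $M$ is a real hypersurface. As $M$ is compact and connected, they define a holomorphic map from a connected neighbourhood of $M$ to $X$. That neighbourhood contains $C$, so the map is constant by Theorem \ref{main}(b).
\end{proof}

\begin{rema}\label{open}
This proof needs a curve inside $M$ and extension of CR maps to both sides of $M$. Neither is available when $M$ is strictly pseudoconvex of dimension three. A CR map on the boundary of the domain $\Omega$ of Corollary \ref{ball} has no reason to extend into $\Omega$. We do not know whether every compact real analytic strictly pseudoconvex CR manifold of dimension three embeds in a compact complex manifold.
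\end{rema}

\end{document}
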